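# A discrete Polyakov inequality and crystallization for tree-weighted maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of spanning trees of an arbitrary planar map in terms of the Liouville action of its curvature, with the constant $1/(12\pi)$ of Polyakov's formula. We deduce that the largest number of spanning trees of a map with $n$ edges has exact order $n^{-7/18}(1.7916\ldots)^n$. For simple planar graphs with $v$ vertices, the exact order is $v^{-11/30}(5.0295\ldots)^v$. Every map within a constant factor of the maximum is a crystal with boundedly many defects, whose curvature sits at $8$ (respectively $12$) well-separated places. Random maps weighted by their blocks and by the $\beta$-th power of their number of spanning trees freeze into such crystals when $\beta$ is a large multiple of $\log n$.

## 1. Introduction

A *planar map* $\mathfrak m$ is a finite connected multigraph drawn without crossings on the sphere, up to orientation-preserving homeomorphism. Let $\tau(\mathfrak m)$ be its number of spanning trees. Maps weighted by $\tau(\mathfrak m)^\beta$ are the standard discretization of two-dimensional gravity with central charge $-2\beta$ [2, 10]. The cases $\beta=0$ (uniform maps) and $\beta=1$ (tree-rooted maps) are solvable. With an extra weight $u$ per $2$-connected block, their phase diagrams were found by Fleurat and Salvy [8] and by Albenque, Fusy and Salvy [1]. Recent preprints prove convergence to Liouville quantum gravity for $\beta=u=1$ [11, 21].

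For general $\beta$, the link with Liouville theory rests on Polyakov's formula [22, 23]. On a smooth surface, the logarithm of the determinant of the Laplacian is an area term, minus $1/(12\pi)$ times the electrostatic energy of the curvature. Discrete versions are known for fine subdivisions of a fixed surface [12, 16]. They do not apply to a map that is irregular at the scale of its edges.

We prove the upper bound in this formula, tested against functions of small gradient, for *every* map (Theorem 1). We then use it to describe the model at zero temperature, that is, the maps with the most spanning trees.

This extremal problem was posed by Kenyon [15]. He conjectured that the growth rate per edge is that of the square lattice, $e^{2\mathrm G/\pi}\approx1.7916$, where $\mathrm G$ is Catalan's constant [4, Conjecture 2.3]. Stoimenow [28] proved the upper bound $1.8393$. For simple planar graphs counted by vertices, the published bounds on the growth rate are $5.0295$ from below [24] and $5.2852$ from above [3].

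Our results go below the exponential scale. We show (Theorem 7) that
$$
\max_{|E(\mathfrak m)|=n}\tau(\mathfrak m)=\Theta\big(n^{-7/18}e^{2\mathrm Gn/\pi}\big),
$$
and that the exponent for triangulations is $11/30$. We then prove that near-extremal maps are crystals with a bounded number of defects (Theorem 8). On the probabilistic side, we show that the block-weighted model freezes at $\beta$ of order $\log n$ (Theorem 10). Open questions are collected in the last section.

## 2. Curvature and spanning trees

### 2.1. The discrete Polyakov inequality

Fix a map $\mathfrak m$ with $n\ge1$ edges and an angle $\theta\in[\pi/6,\pi/3]$. The barycentric subdivision of $\mathfrak m$ has $4n$ triangles, and one *node* for each vertex, edge and face. Make each triangle Euclidean, with hypotenuse $1$, a right angle at its edge-node and the angle $\theta$ at its vertex-node. This gives a piecewise flat sphere $S$ of area $n\sin2\theta$.

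The *curvature* $K_\nu$ of a node $\nu$ is $2\pi$ minus the total angle at $\nu$, so that $\sum_\nu K_\nu=4\pi$. A *test function* is a continuous function on $S$ that is affine on each triangle. Test functions are *separated* if, on each triangle, at most one of them is non-constant.

Let $\Lambda(t)=-\int_0^t\log(2\sin\pi s)\,ds$, so that $\Lambda(1-t)=-\Lambda(t)$. Set
$$
\mathsf f(\theta)=\frac{2\theta}{\pi}\log\tan\theta+2\Lambda\Big(\frac\theta\pi\Big)+2\Lambda\Big(\frac12-\frac\theta\pi\Big).
$$
This is Kenyon's free energy per edge for flat isoradial graphs [17].

**Theorem 1 (Discrete Polyakov inequality).** *There are absolute constants $\delta_0,C_0>0$ with the following property. Let $o$ be the midpoint of a hypotenuse. Let $\varphi_1,\dots,\varphi_J$ be separated test functions with $\|\nabla\varphi_j\|_\infty\le\delta_0$. Then*
$$
\log\tau(\mathfrak m)+(|V(\mathfrak m)|-1)\log\tan\theta\ \le\ n\,\mathsf f(\theta)-\sum_{j=1}^J\mathcal L(\varphi_j),
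$$
*where*
$$
\mathcal L(\varphi)=\frac1{12\pi}\Big(2\sum_\nu K_\nu\big(\varphi(\nu)-\varphi(o)\big)-\big(1+C_0\|\nabla\varphi\|_\infty\big)\int_S|\nabla\varphi|^2\Big).
$$

*Remark.* Without the term in $C_0$, the supremum of $\mathcal L$ is $1/(12\pi)$ times the energy of the charge distribution $K-4\pi\delta_o$. This is Polyakov's expression in the chart sending $o$ to infinity. Section 4.2 shows that the constant is optimal. The case $J=0$, $\theta=\pi/4$ is the exponential bound conjectured by Kenyon.

### 2.2. Perfect matchings of the dual graph

Let $\Gamma$ be the dual of the barycentric subdivision. It is cubic, and its faces are the nodes. It is bipartite: colour the triangles black or white according to their orientation. Orient its edges from white to black. For a function $\eta$ on the nodes, let $\mathrm d\eta(e)$ be its value on the left of $e$ minus its value on the right. Let $e_0$ be the edge through $o$, with the node $\nu_0$ on its right and $\nu_1$ on its left.

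A *fractional matching* is a function $u\ge0$ on $E(\Gamma)$ with sum $1$ at every vertex. It is a convex combination of perfect matchings. Fix a perfect matching $M^\circ$. The *height* $h_u$ is defined by $\mathrm dh_u=u-M^\circ$ and $h_u(\nu_0)=0$. With degrees taken in $\Gamma$, set
$$
\kappa_\nu(u)=1-\tfrac12\deg\nu+\sum_{e\in\partial\nu}u_e-\mathbf 1_{\nu\in\{\nu_0,\nu_1\}},
\qquad
\{u,u'\}=\sum_\nu(h_u-h_{u'})(\nu)\,\kappa_\nu(u).
$$
Euler's formula gives $\sum_\nu\kappa_\nu(u)=0$. The bracket is a version of the skew form of Goncharov and Kenyon [9].

Let $\pi p_e$ be the angle opposite to the side crossed by $e$, and let $w_e=2\sin\pi p_e$. Then $p$ is a fractional matching. Summing angles around each node gives, for every test function $\eta$,
$$
\sum_\nu\eta(\nu)\kappa_\nu(p)=\frac1{2\pi}\sum_\nu K_\nu\big(\eta(\nu)-\eta(o)\big).\tag{1}
$$
Let $v_1,v_2,v_3$ be the nodes around a white vertex $v$, in counterclockwise order. Grouping edges by their white endpoint gives
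$$
\{p+\mathrm d\eta,\,p+\mathrm d\eta'\}=\sum_\nu(\eta-\eta')(\nu)\kappa_\nu(p)+\sum_{v}\sum_{i\bmod 3}\big(\eta(v_i)\eta'(v_{i+1})-\eta(v_{i+1})\eta'(v_i)\big).\tag{2}
$$
So the bracket is skew-symmetric and affine in each argument. The term of $v$ vanishes if, on the triangle $v$, one of $\eta,\eta'$ is an affine function of the other.

Define
$$
\mathcal H(u)=\sum_e\Lambda(u_e),\qquad\Psi(u)=\mathcal H(u)+\sum_eu_e\log w_e .
$$
One has $\Lambda''(t)=-\pi\cot\pi t$. By the cotangent formula, the Hessian of $\Lambda(u_1)+\Lambda(u_2)+\Lambda(u_3)$ on $\{u_1+u_2+u_3=1\}$ is $-2\pi$ times the Dirichlet form of a triangle with angles $\pi u_i$. Hence $\Psi$ is strictly concave in the interior, and its critical point $p$ is its unique maximizer. Taylor's formula gives, with an absolute constant $C$,
$$
\Psi(p)-\Psi(p+\mathrm d\eta)\le\frac\pi2\big(1+C\|\nabla\eta\|_\infty\big)\int_S|\nabla\eta|^2\qquad\text{if }\|\nabla\eta\|_\infty\le\tfrac1{12}.\tag{3}
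$$

The symmetric difference of two perfect matchings $M,M'$ consists of disjoint *loops*. They cut the sphere into open *regions*, on each of which $h=h_M-h_{M'}$ is constant. The *inside* of a loop $\gamma$ avoiding $e_0$ is the side not containing $e_0$. Let $h^{\rm in}_\gamma$ and $h^{\rm out}_\gamma$ be the values of $h$ just inside and just outside $\gamma$. They differ by $1$.

**Lemma 2.** *For every function $g$,*
$$
\sum_\nu g(h(\nu))\kappa_\nu(M)=\sum_\nu g(h(\nu))\kappa_\nu(M')=\sum_{\gamma\not\ni e_0}\big(g(h_\gamma^{\rm in})-g(h_\gamma^{\rm out})\big).
$$

*Proof.* Let $R$ be a region. Its interior vertices are matched among themselves, and half of its boundary edges lie in $M$. So the sum of $1-\frac12\deg\nu+|M\cap\partial\nu|$ over $\nu\subset R$ is the Euler characteristic $\chi(R)$. This equals $2$ minus the number of boundary loops of $R$.

After subtracting the number of $\nu_0,\nu_1$ lying in $R$, we get the number of loops avoiding $e_0$ that have $R$ just inside, minus the number that have $R$ just outside. The same holds for $M'$. ∎

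Spanning trees appear through a sum with complex phases. Writing $w^M=\prod_{e\in M}w_e$, let
$$
Y(t,u)=\sum_{M\ni e_0}w^Me^{-i\pi t\{M,u\}} .
$$

**Lemma 3.** *One has*
$$
\log|Y(1,p)|-\Psi(p)=\log\tau(\mathfrak m)+(|V(\mathfrak m)|-1)\log\tan\theta-n\,\mathsf f(\theta).
$$

*Proof.* Let $\lambda=-ie^{i\theta}\sin\theta$, so that $1-\lambda=e^{i\theta}\cos\theta$. Give an edge of $\Gamma$ the weight $-2$ if it crosses a hypotenuse, $2(1-\lambda)$ if it crosses an edge of $\mathfrak m$, and $2\lambda$ otherwise. These weights have moduli $w_e$.

Turning around any white vertex in a suitable fixed direction, the argument increases by $\pi(p_e+p_{e'})$ from an edge $e$ to the next edge $e'$. So the alternating product of the phases around a node $\nu$ is $\exp(\pm i\pi\sum_{e\in\partial\nu}p_e)$, with the same sign for all nodes.

Let $M,M'$ contain $e_0$. Lemma 2 shows that $\sum_\nu h(\nu)(1-\frac12\deg\nu)$ has the parity of $|M\setminus M'|$ plus the number of loops. This is the parity of the permutation taking $M$ to $M'$. Therefore, in the determinant of the weighted adjacency matrix, the terms of $M$ and $M'$ have relative phase
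$$
\exp\Big(\pm i\pi\sum_\nu h(\nu)\kappa_\nu(p)\Big)=\exp\big(\pm i\pi(\{M,p\}-\{M',p\})\big).
$$
So $|Y(1,p)|$ is twice the modulus of the cofactor of $e_0$.

Index both the white and the black vertices by the hypotenuses, that is, by the $2n$ corners of $\mathfrak m$. The matrix is then $-2(I-P)$. Here $P$ moves to the next corner around the vertex with weight $1-\lambda$, and to the next corner around the face with weight $\lambda$.

Now use a separate variable $\lambda_e$ for each edge of $\mathfrak m$. Each one enters $P$ through a matrix of rank one, so the principal cofactor of $I-P$ is multi-affine. If $(\lambda_e)$ is the indicator of a spanning subgraph $T$, then $P$ is the permutation following the contours of $T$. The cofactor is then $1$ if there is a single contour, that is, if $T$ is a spanning tree, and $0$ otherwise. Hence
$$
|Y(1,p)|=(4\cos\theta)^n\,\tau(\mathfrak m)(\tan\theta)^{|V(\mathfrak m)|-1}.
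$$
Direct substitution gives $\Psi(p)=n\log(4\cos\theta)+n\,\mathsf f(\theta)$. ∎

## 3. Enumeration of webs at a root of unity

We prove Theorem 1 in three steps. We first superpose $k$ perfect matchings with positive weights, and show that adding one more inserts a factor $Y$ (Proposition 4). We then bound the total weight from above (Lemma 5) and from below (Lemma 6). Comparing the two bounds gives the estimate on $Y$.

The sums below are reduced Murakami–Ohtsuki–Yamada evaluations [20]; see [25] for their expression by bicoloured loops and [6] for their relation to dimers. The positive weights are those of restricted height models [14, 30]. The cancellation of poles by Kempe moves follows an idea of Robert and Wagner [26]. We give direct proofs.

### 3.1. A positive expansion

Fix an integer $N\ge2$ and write $[x]=2\sin(\pi x/N)$. For $0\le k<N$, a *$k$-web* is a function $\mathbf j:E(\Gamma)\to\mathbb Z_{\ge0}$ with sum $k$ at every vertex.

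*Boundary data* for $\mathbf j$ consist of integers $x_1,\dots,x_k$ and a set $A\subset\{1,\dots,k\}$ of size $j_{e_0}$. We require that the $x_a$ be distinct modulo $N$, and likewise the $x_a+\mathbf 1_{a\in A}$. For instance, one can take $x_a=a$ and let $A$ consist of the largest indices.

A *colouring* is a sequence of perfect matchings $M_1,\dots,M_k$ with sum $\mathbf j$, such that $e_0\in M_a$ exactly when $a\in A$. The *position* of colour $a$ at a node is $x_a(\nu)=x_a+h_{M_a}(\nu)$. We write $x_{ab}=x_a-x_b$. The colouring is *admissible* if the positions at every node are distinct modulo $N$. Its *weight* is $\prod_{a<b}\phi_{ab}$, where, by Lemma 2,
$$
\phi_{ab}=\prod_\nu[x_{ab}(\nu)]^{\kappa_\nu(M_a)}=\prod_\nu[x_{ab}(\nu)]^{\kappa_\nu(M_b)}=\prod_{\gamma\not\ni e_0}\frac{[(x_{ab})^{\rm in}_\gamma]}{[(x_{ab})^{\rm out}_\gamma]}.\tag{4}
$$
The last product is over the loops of $(M_a,M_b)$. One has $\phi_{ab}=\phi_{ba}$. Admissible colourings have positive weight, since each ratio involves two consecutive integers not divisible by $N$.

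**Proposition 4.** *The total weight $W(\mathbf j)$ of the admissible colourings does not depend on the boundary data. If $k\ge2$ and $j_{e_0}\ge1$, then*
$$
W(\mathbf j)=\sum_{M\ni e_0,\ M\le\mathbf j}\exp\Big(-i\pi\tfrac{k-1}N\Big\{M,\tfrac{\mathbf j-M}{k-1}\Big\}\Big)\,W(\mathbf j-M).\tag{5}
$$

*Proof.* Replace $x_k$ by a complex variable $y$. Let $G(y)$ be the total weight of the colourings whose first $k-1$ colours are admissible. This function is meromorphic and $N$-periodic, with poles only at integers. As $\operatorname{Im}y\to\pm\infty$, one has $\phi_{ka}\to\exp(\mp i\pi\{M_k,M_a\}/N)$.

We claim that $G$ has no pole, and that the non-admissible colourings contribute $0$ at $y=x_k$. Then $G$ is constant by Liouville's theorem, and $G(x_k)=G(i\infty)$. This is (5) if $k\in A$, and the same recurrence over $M\not\ni e_0$ if $k\notin A$. Relabel the colours so that $A$ comes last, and iterate. The resulting expression does not involve the $x_a$, which proves the proposition.

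To prove the claim, fix an integer $y_0$ and a colouring that is not admissible at $y=y_0$. A *collision region* is a region of some pair $(M_k,M_a)$ on which $x_{ka}\equiv0\pmod N$. These regions are disjoint, because the first $k-1$ colours are admissible. Let $c\in\{0,1,2\}$ be the number of $\nu_0,\nu_1$ lying in them. By (4) and the proof of Lemma 2, the weight has order $\sum_R\chi(R)-c$ at $y_0$, where the sum is over collision regions.

The complement of a region consists of closed discs, its *holes*. Call a hole of a collision region *empty* if it contains no collision region. Form a graph whose vertices are the collision regions and the components of the complement of their union, with one edge for each boundary loop of each collision region. By the Jordan curve theorem this graph is a tree. Its leaves of the second kind are the empty holes, which are therefore disjoint. Since $\sum(2-\deg)=2$ in any tree,
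$$
\sum_R\chi(R)+\#\{\text{empty holes}\}\ge2.\tag{6}
$$

Let $B$ be an empty hole not containing $e_0$, belonging to a collision region of $(M_k,M_a)$. *Flip* $B$ by exchanging $M_k$ and $M_a$ on the edges of $B$. At $y=y_0$, this exchanges the positions of $k$ and $a$ modulo $N$ inside $B$, and changes no other position. So it preserves the collision regions and the admissibility of the first $k-1$ colours. These flips are commuting involutions.

For a third colour $b$, write
$$
\phi_{kb}\phi_{ab}=\prod_\nu\big([x_{kb}(\nu)][x_{ab}(\nu)]\big)^{\kappa_\nu(M_b)}.
$$
The flip affects only the factors with $\nu\subset B$. At $y_0$ these factors are non-zero and unchanged. In the loop formula for $\phi_{ka}$, the flip changes the sign of $[x_{ka}]$ throughout $B$ when $y=y_0$. These signs cancel for every loop except $\partial B$.

Hence the flip multiplies the weight by a function $\rho_B(y)$, analytic near $y_0$, with $\rho_B(y_0)=-1$. This function is unaffected by the other flips. The total weight of an orbit is thus the weight of one of its elements times $\prod_B(1+\rho_B(y))$.

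Let $\iota\in\{0,1\}$ be the number of empty holes containing $e_0$. By (6), the weight of the orbit has order at least $2-c-\iota$ at $y_0$. If $\iota=1$, that hole contains $\nu_0$ or $\nu_1$, so $c\le1$. The order is therefore nonnegative. When $y_0=x_k$ one has $c=0$, and the order is positive. ∎

### 3.2. Upper and lower bounds

In the rest of this section, implicit constants may depend on $\Gamma$.

**Lemma 5.**

1. *There is a function $\varrho$, with $\varrho(t)\to0$ as $t\to1$, such that every $k$-web with $N/2\le k<N$ satisfies*
$$
\tfrac1N\log W(\mathbf j)\le\mathcal H(\mathbf j/k)+\varrho(k/N)+O(\log N/N).
$$
2. *If $k=N-1$, every $k$-web has an admissible colouring with $x_a=a$ and weight $\exp(N\mathcal H(\mathbf j/k)+o(N))$, uniformly in $\mathbf j$.*

*Proof.* Order the white vertices and choose a node $\nu_v$ around each of them. We take $\nu_v=\nu_0$ for the first one, and each later $\nu_v$ incident to an earlier white vertex. This is possible because $\Gamma$ is connected. Write $a\prec_vb$ if the edge of colour $a$ at $v$ comes strictly before that of colour $b$, counterclockwise from $\nu_v$. Set
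$$
\omega_v=\prod_{a\prec_vb}\frac{[x_{ab}(\nu_v)+1]}{[x_{ab}(\nu_v)]},\qquad\Delta_\nu=\prod_{a<b}\big|[x_{ab}(\nu)]\big| .
$$
In (4), group the terms $|M_a\cap\partial\nu|$ by white vertices. The vertex $v$ contributes $\omega_v\Delta_{\nu_v}^2$. So an admissible colouring has weight
$$
\prod_v\omega_v\prod_\nu\Delta_\nu^{n_\nu},\tag{7}
$$
where the integers $n_\nu$ depend only on $\Gamma$ and the chosen nodes, and sum to $0$.

Fix distinct positions at $\nu_v$, and let $j_1,j_2,j_3$ be the values of $\mathbf j$ at $v$. Macdonald's identity [18, III.(1.4)] states that
$$
\sum\omega_v=\frac{[k]!}{[j_1]!\,[j_2]!\,[j_3]!},\tag{8}
$$
where the sum is over all ways to distribute the colours among the three edges. All its terms are nonnegative.

For adjacent nodes, $\Delta_{\nu'}/\Delta_\nu$ is a term of such a sum with $j_3=0$. It is therefore at most $B_k=\max_j[k]!/([j]!\,[k-j]!)$. So the second product in (7) is at most $B_k^{O(1)}$.

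The positions at $\nu_v$ are determined by the colours at earlier vertices. Summing over the white vertices from last to first shows that $W(\mathbf j)$ is at most $B_k^{O(1)}$ times the product of the right-hand sides of (8). Finally, $\log[j]!=-N\Lambda(j/N)+O(\log N)$. Since $\Lambda$ is continuous and $\Lambda(t)+\Lambda(1-t)=0$, the first assertion follows.

For the second, set $h_a=\lfloor h_{\mathbf j/k}+(a-1)/k\rfloor$ and $M_a=M^\circ+\mathrm dh_a$. Since $0\le j_e\le k$, each $M_a$ takes values in $\{0,1\}$, so it is a perfect matching. Hermite's identity gives $\sum_aM_a=\mathbf j$. Moreover $h_1\le\dots\le h_k\le h_1+1$, so the positions $a+h_a$ are distinct modulo $N$.

As $k=N-1$, the positions at each node form an interval of $\mathbb Z/N\mathbb Z$. All the $\Delta_\nu$ are thus equal. Also, (8) has a single non-zero term, in which the rank of the edge weakly decreases along this interval. So the weight equals the product of the right-hand sides of (8). ∎

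**Lemma 6.** *Let $I\subset\mathbb R/\mathbb Z$ be an arc of length less than $1$. Let $u$ be a step function from $I$ to the fractional matchings. Along some sequence $N\to\infty$, there are webs $\mathbf j$ such that $\mathbf j/N\to\int_Iu$ and*
$$
\liminf\frac{\log W(\mathbf j)}N\ge\int_I\mathcal H(u(x))\,dx+\frac12\iint_{I^2}\pi\cot\pi(x-x')\,\{u(x),u(x')\}\,dx\,dx'.
$$

*Proof.* It suffices to exhibit one admissible colouring with this weight. Let $u=u_i$ on the step $I_i$. Take $N=mL$, where we let $m\to\infty$ first and then $L\to\infty$.

Choose $(L-1)$-webs $\mathbf j^i$ with $\mathbf j^i/L\to u_i$. Let $(M^i_a)$ be their colourings from Lemma 5(2), applied with $L$ in place of $N$. For each $r\in\mathbb Z/m\mathbb Z$ such that $[r-1,r+2]\subset mI_i$, introduce colours $(r,a)$ for $1\le a<L$. The colour $(r,a)$ has matching $M_a^i$ and initial position $rL+a$.

Two colours of the same step never share a position, as one sees by reducing modulo $L$. Nor do two colours of different steps when $L$ is large, since heights are bounded. So the colouring is admissible.

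Let $\rho=r-r'$. A loop of the colours $(r,a)$ and $(r',b)$ contributes to the logarithm of the weight the term
$$
g(\rho)=\log\left|\frac{\sin(\pi(\rho L+s')/N)}{\sin(\pi(\rho L+s)/N)}\right|,
$$
where the integers $s$ and $s'=s\pm1$ do not depend on $r,r'$ within given steps. Let $\|\rho\|$ be the distance from $\rho$ to $0$ modulo $m$. Then $g(0)=O_L(1)$, and otherwise
$$
g(\rho)=(s'-s)\frac\pi N\cot\frac{\pi\rho}m+O_L(\|\rho\|^{-2}).\tag{9}
$$

Consider first two different steps. By Lemma 2, the sum of $s'-s$ over the loops of two colours is their bracket. The errors in (9) add up to $O_L(\log m)$. After division by $N$, the main terms are Riemann sums for the double integral.

Now consider a single step, and replace $g$ by its even part, which is $O_L(\|\rho\|^{-2})$. Letting $r'$ range over all of $\mathbb Z/m\mathbb Z$ changes the sum by $O_L(\log m)$. The multiplication formula for the sine gives
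$$
\sum_{\rho\bmod m}g(\rho)=\log\left|\frac{\sin(\pi s'/L)}{\sin(\pi s/L)}\right|.
$$
So each $r$ contributes exactly the logarithm of the weight of $(M^i_a)$, which is $L\mathcal H(u_i)+o(L)$. A diagonal extraction concludes the proof. ∎

### 3.3. Proof of Theorem 1

For $|\xi|>1/2$, let $\ell(\xi)=\log\frac{\xi-1/2}{\xi+1/2}$. All integrals in $\xi$ are over this set. Write $\delta_j=\|\nabla\varphi_j\|_\infty$. Let $g_j$ be compactly supported step functions with $|g_j|\delta_j\le1/12$, and let $\eta_\xi=\sum_jg_j(\xi)\varphi_j$. We first prove that
$$
\log|Y(1,p)|\le\Psi(p)-\mathcal G,\tag{10}
$$
where
$$
\mathcal G=\int\Big(\ell(\xi)\sum_\nu\eta_\xi(\nu)\kappa_\nu(p)+\Psi(p+\mathrm d\eta_\xi)-\Psi(p)\Big)d\xi .
$$

Apply Lemma 6 to the complement $I$ of $[-\varepsilon/2,\varepsilon/2]$, with $u(x)=p+\mathrm d\eta_{x/\varepsilon}$ for $\varepsilon/2<|x|\le1/2$. The last sum in (2) vanishes because the $\varphi_j$ are separated. Moreover,
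$$
\mathrm{p.v.}\!\int_I\pi\cot\pi(x-x')\,dx'=\log\frac{\sin\pi(x-\varepsilon/2)}{\sin\pi(x+\varepsilon/2)},
$$
which is $\ell(\xi)+o(1)$ at $x=\varepsilon\xi$, uniformly for bounded $\xi$. We obtain $k_0$-webs $\mathbf j^0$, with $k_0/N\to1-\varepsilon$, such that
$$
\liminf\tfrac1N\log\big(W(\mathbf j^0)w^{\mathbf j^0}\big)\ge(1-\varepsilon)\Psi(p)+\varepsilon\mathcal G+o(\varepsilon).\tag{11}
$$

For $k_0\le k<N$, let $F_k$ be the sum of $W(\mathbf j)w^{\mathbf j}$ over the $k$-webs with $k-j_{e_0}=k_0-j^0_{e_0}$. It has polynomially many terms, all nonnegative. By (5), for $k<N-1$,
$$
F_{k+1}=\sum_{\mathbf j}W(\mathbf j)w^{\mathbf j}\,Y(k/N,\mathbf j/k),
$$
where the sum is over the same $k$-webs.

Fix $0<\delta<|Y(1,p)|/2$. Choose a neighbourhood $\mathcal U$ of $p$ such that $|Y(t,u)-Y(1,p)|\le\delta$ for $u\in\mathcal U$ and $t$ close to $1$. There is $c>0$ such that $\Psi\le\Psi(p)-3c$ outside $\mathcal U$. By Lemma 5(1), for small $\varepsilon$ and large $N$, the webs with $\mathbf j/k\notin\mathcal U$ contribute at most $e^{N(\Psi(p)-2c)}$ to $F_k$. Consequently,
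$$
F_k\ge e^{N(\Psi(p)-c)}\quad\Longrightarrow\quad F_{k+1}\ge\big(|Y(1,p)|-2\delta\big)F_k .
$$
There are only about $\varepsilon N$ values of $k$. So for small $\varepsilon$, (11) and induction show that the hypothesis holds for all of them. Since $F_{N-1}\le e^{N\Psi(p)+o(N)}$ by Lemma 5(1), we get
$$
(1-\varepsilon)\Psi(p)+\varepsilon\mathcal G+o(\varepsilon)+\varepsilon\log\big(|Y(1,p)|-2\delta\big)\le\Psi(p).
$$
Letting $\varepsilon\to0$ and then $\delta\to0$ proves (10).

By separation, $\mathcal G$ is a sum over $j$. By (1) and (3), its $j$-th term is at least
$$
\frac{\int g_j\ell}{2\pi}\sum_\nu K_\nu\big(\varphi_j(\nu)-\varphi_j(o)\big)-\frac\pi2\Big(\int g_j^2+C\delta_j\int|g_j|^3\Big)\int_S|\nabla\varphi_j|^2 .
$$
By approximation, we may use any $g_j\in L^2$ with $|g_j|\delta_j\le1/12$. Now $\ell\in L^3$, and
$$
\int\ell^2=2\int_0^\infty\log^2(1+1/y)\,dy=\frac{2\pi^2}3 .
$$
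Take $g_j=\gamma_j\,\ell\,\mathbf 1_{|\ell|\le1/\delta_j}$, where $\gamma_j$ is chosen so that $\int g_j\ell=1/3$. Then $\gamma_j=(1+O(\delta_j))/(2\pi^2)$, which is less than $1/12$ for small $\delta_0$. Also $\frac\pi2\int g_j^2=(1+O(\delta_j))/(12\pi)$, with absolute constants. So the $j$-th term is at least $\mathcal L(\varphi_j)$, and Lemma 3 concludes the proof. ∎

## 4. Maps with the most spanning trees

We treat two families together. For $d=4$, let $\mathcal M^d_n$ be the set of all maps with $n$ edges. For $d=6$, let it be the set of triangulations with $n$ edges, where $3$ divides $n$.

Take $\theta=\pi/d$. A vertex then has curvature $2\pi(1-\deg/d)$. So does a face when $d=4$, and all other nodes are flat. Nodes of non-zero curvature are called *cone points*. The *defect* of $\mathfrak m$ is
$$
\operatorname{def}(\mathfrak m)=\sum|\deg-d|,
$$
where the sum is over the cone points and degrees are taken in $\mathfrak m$. Set
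$$
z_d=2\Lambda\Big(\frac1d\Big)+2\Lambda\Big(\frac12-\frac1d\Big),\qquad\alpha_d=\frac13+\frac1{6(d-1)} .
$$
Thus $z_4=2\mathrm G/\pi$ and $\alpha_4=7/18$, while $e^{3z_6}=5.0295\ldots$ and $\alpha_6=11/30$. Below, $c$ and $C$ denote positive constants that may change from line to line.

**Theorem 7 (Exact order of the maximum).** *For $d\in\{4,6\}$, every $\mathfrak m\in\mathcal M_n^d$ satisfies*
$$
\tau(\mathfrak m)\le C\,n^{-\alpha_d}\,e^{z_dn-c\operatorname{def}(\mathfrak m)} .
$$
*Moreover, $\max_{\mathcal M^d_n}\tau=\Theta(n^{-\alpha_d}e^{z_dn})$. In particular, the largest number of spanning trees of a simple planar graph with $v$ vertices is $\Theta(v^{-11/30}e^{3z_6v})$.*

**Theorem 8 (Crystallization).** *For every $\varepsilon>0$ there is $C$ such that the following holds for $n\ge C$. If $\mathfrak m\in\mathcal M_n^d$ and $\tau(\mathfrak m)\ge\varepsilon\max_{\mathcal M_n^d}\tau$, then $\operatorname{def}(\mathfrak m)\le C$. Moreover, the cone points split into clusters of diameter at most $C$ such that:*

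- *exactly $2d$ clusters have total curvature $2\pi/d$, and their mutual distances are at least $\sqrt n/C$;*
- *all other clusters have total curvature $0$.*

### 4.1. The upper bound

It is convenient to build Lipschitz functions on $S$ and to discretize them afterwards.

**Lemma 9.** *Let $\psi$ be a Lipschitz function on $S$. Suppose it is locally constant outside a closed set $X$ lying at distance at least $10$ from the cone points. Then there is a test function $\varphi$, equal to $\psi$ at distance more than $3$ from $X$, such that*
$$
\|\nabla\varphi\|_\infty\le C\|\nabla\psi\|_\infty\qquad\text{and}\qquad\int_S|\nabla\varphi|^2\le\int_S|\nabla\psi|^2 .
$$

*Proof.* Near any point of $X$, the surface unfolds onto a periodic triangulation of the plane. Let $Q$ be the Voronoi cell of its period lattice. This cell lies in the unit disc and does not depend on the unfolding.

For nodes within distance $5$ of $X$, let $\varphi(\nu)$ be the mean of $\psi$ over $\nu+Q$. For the others, let $\varphi(\nu)=\psi(\nu)$. Only the energy bound needs proof.

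The cotangent formula reads $\int|\nabla\varphi|^2=\sum_e\cot(\pi p_e)\,\mathrm d\varphi(e)^2$, and its coefficients are nonnegative. Let $\vec e$ be the side crossed by $e$. By Jensen's inequality, $\mathrm d\varphi(e)^2$ is at most the mean of $\langle\nabla\psi,\vec e\,\rangle^2$ over the translates of this side by $Q$.

The translates of $Q$ by the periods tile the plane. So the resulting integrand at a point is $|Q|^{-1}\sum\cot(\pi p_e)\langle\nabla\psi,\vec e\,\rangle^2$, summed over one period. This equals $|\nabla\psi|^2$, by the cotangent formula for a linear function. ∎

*Proof of the upper bound in Theorem 7.* Let $D=\operatorname{def}(\mathfrak m)\ge2d$. There are at most $D$ cone points, and their angles sum to at most $3\pi D$. So their $s$-neighbourhood has area at most $\frac32\pi Ds^2$. Choose $o$ at maximal distance $R$ from the cone points. Then
$$
(1+R)^2\ge cn/D.\tag{12}
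$$
A triangulation has $n/3+2$ vertices. Hence, for both values of $d$, Theorem 1 reads
$$
\log\tau(\mathfrak m)\le z_dn+O(1)-\sum_j\mathcal L(\varphi_j),
$$
and the term $O(1)$ is zero for $d=4$. We use three families of test functions.

*Bumps at the cone points.* Let $\varphi_*$ equal $\delta$ at the nodes of positive curvature other than $\nu_0,\nu_1$, and $0$ at all other nodes. The total positive curvature is $2\pi+\pi D/d\ge4\pi$, and each node carries at most $5\pi/3$ of it. So $\mathcal L(\varphi_*)\ge(c\delta-C\delta^2)D$. For a small fixed $\delta$, this gives
$$
\mathcal L(\varphi_*)\ge c_0D\tag{13}
$$
with $c_0>0$. If $R<100$, then $n\le CD$ and the proof is complete. Assume from now on that $R\ge100$, and let $A$ be a large constant. To *trim* an interval is to remove a length $10$ at each end.

*Rings around $o$.* For each trimmed dyadic interval $I\subset[A,R/3]$, let
$$
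\psi(y)=-\int_I\frac2s\,\mathbf 1_{\operatorname{dist}(y,o)\le s}\,ds .
$$
The circle of radius $s$ about $o$ has length at most $2\pi s$. Hence
$$
\int_S|\nabla\psi|^2\le8\pi\int_I\frac{ds}s=\sum_\nu K_\nu\big(\psi(\nu)-\psi(o)\big).
$$
After Lemma 9, this function contributes at least $\frac23(1-C/\min I)\int_Ids/s$. In total, the rings contribute at least $\frac23\log(R/A)-C$.

*Rings around the positive curvature.* We adapt the ball growth of Jerrard and Sandier [13, 27]. Let $U(0)$ be the closed $10$-neighbourhood of the cone points. The *charge* of a component is its total curvature divided by $2\pi$. It lies in $\frac1d\mathbb Z$.

For $0\le s\le R/3$, define $U(s)$ by letting the components of positive charge expand at unit speed while the others stay fixed. Components merge when they touch, which happens fewer than $D$ times. Let $U^+(s)$ be the union of the components of positive charge, and $\Omega(s)$ its total charge. Then $2\le\Omega\le D$.

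The perimeter of an expanding component of charge $\omega$ grows at rate at most $2\pi(1-\omega)$. This is Fiala's inequality [7], and here it is elementary. The boundary consists of circular arcs meeting at inward corners, with turning angles $a_i$. Apart from finitely many times, at which the length cannot jump upward, its derivative is the total angle of the arcs minus $\sum2\tan(a_i/2)$. By Gauss–Bonnet this is at most $2\pi(\chi-\omega)$, and $\chi\le1$.

Since $\omega\ge1/d$, one has $1-\omega\le(d-1)\omega$. Also $|\partial U(0)|\le30\pi D$. Therefore
$$
|\partial U(s)|\le P(s):=AD+2\pi(d-1)\int_0^s\Omega .
$$

Cut $[0,R/3]$ at the merging times and at the powers of $2$, and trim the pieces. For each remaining interval $I$, let
$$
\psi(y)=2\pi\int_I\frac{\Omega(s)}{P(s)}\,\mathbf 1_{y\in U^+(s)}\,ds .
$$
Then $\psi(o)=0$, and the coarea formula gives
$$
\int_S|\nabla\psi|^2\le4\pi^2\int_I\frac{\Omega^2}P=\sum_\nu K_\nu\psi(\nu).
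$$
Let $\epsilon(s)=D/(AD+s)$. For $s\in I$, both $\|\nabla\psi\|_\infty$ and $P'(s)/P(s)$ are at most $C\epsilon(s)$. After Lemma 9, the contribution of $\psi$ is thus at least
$$
\frac\pi3\int_I(1-C\epsilon)\frac{\Omega^2}P\ \ge\ \frac1{3(d-1)}\int_I(1-C\epsilon)\frac{P'}P .\tag{14}
$$
The terms in $\epsilon$ cost at most $C\int_0^\infty\epsilon^2=CD/A$. Trimming costs at most $CD/A$ at the merging times, and at most $C\log(AD)$ at the powers of $2$. Since $P(R/3)\ge R$, the total contribution is at least
$$
\frac{\log R}{3(d-1)}-C\log(AD)-\frac{CD}A .
$$

*Conclusion.* Because of the trimming, the gradients of all the functions $\psi$ are supported at distance at least $10$ from each other and from the cone points. So the test functions of the three families are separated. For large $A$, their gradients are at most $\delta_0$ and $C/A\le c_0/2$. Adding the contributions gives
$$
\log\tau(\mathfrak m)\le z_dn-2\alpha_d\log R-\tfrac12c_0D+C\log D .
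$$
The bound now follows from (12). ∎

### 4.2. A matching construction

We use the following case of the theorem of Izyurov and Khristoforov [12]. Consider a fixed closed surface glued from unit squares or from equilateral triangles, with cone angles $2\pi\beta_i$. The graph of its $t$-fold subdivision satisfies
$$
\log\tau=z_dn-\frac16\sum_i\big(\beta_i^{-1}-\beta_i\big)\log t+O(1).\tag{15}
$$
When there are $2d$ cone points with $\beta_i=1-1/d$, the coefficient of $\log t$ is $-2\alpha_d$. It remains to reach every value of $n$.

*Proof of the lower bound in Theorem 7.* For $d=4$, take a lattice rectangle with sides $4t+x_1$ and $4t-x_1$. Cut off its corners along diagonals, with legs $t\pm x_2$ and $t\pm x_3$. Glue two copies of this octagon along their boundary. The result is a quadrangulation with $56t^2-4\sum x_i^2$ edges, whose cone points are eight vertices of degree $3$.

For $d=6$, take a regular hexagon of side $3t$ in the triangular lattice. Cut off isosceles corners with legs $t\pm x_1$, $t\pm x_2$ and $t\pm x_3$, and glue two copies. The result is a simple triangulation with $144t^2-6\sum x_i^2$ edges, whose cone points are twelve vertices of degree $5$.

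Sums of three squares have bounded gaps. So we can reach $n-O(1)$ edges with $t$ of order $\sqrt n$ and $x_i=O(\sqrt t)$. Adding $O(1)$ pendant edges (for $d=4$) or vertices of degree $3$ (for $d=6$) gives exactly $n$ edges and does not decrease $\tau$.

Formula (15) applies when $x=0$. We check that $\log\tau-z_dn$ changes by $O(1)$ as $x$ varies. Let $\Delta$ be the graph Laplacian, and $q_s$ the diagonal heat kernel of the infinite lattice. Set $E(s)=\operatorname{tr}e^{-s\Delta}-|V|q_s$. The lattice has tree entropy $dz_d/2$ per vertex [17], so the matrix-tree theorem gives
$$
\log(|V|\tau)-\frac{dz_d}2|V|=\int_0^\infty\big(1-e^{-s}-E(s)\big)\frac{ds}s .
$$

Our graphs are uniformly roughly isometric to a sphere of radius $t$. They therefore satisfy uniform volume doubling and Poincaré inequalities, and hence uniform Gaussian heat kernel bounds [5]. For $s\ge t^2$, this gives $|1-E(s)|\le Ct^2/s$.

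For $s\le t^2$, the paths leaving a ball of radius $ct$ contribute at most $Cs/t^4$ to a diagonal entry of $e^{-s\Delta}$. Each such ball is either flat or contained in one of $2d$ cones, which do not depend on $x$. So $E(s)$ varies with $x$ by at most $Cs/t^2$. Both errors have a bounded integral against $ds/s$.

Finally, every simple planar graph with $v\ge3$ vertices is a spanning subgraph of a triangulation with $3v-6$ edges. The triangulations built above are simple, so the last assertion follows. ∎

### 4.3. Structure of near-extremal maps

*Proof of Theorem 8.* Constants may now depend on $\varepsilon$. Theorem 7 gives $D\le C$, and then (12) gives $R\ge c\sqrt n$.

Consider the growth process of Section 4.1 on a maximal interval $[t,t')$ without merging. Let $\omega_i$ be the positive charges, and set $\Xi=\max(1,\sum_i(1-\omega_i))$. On this interval we may use the sharper perimeter bound
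$$
P(s)=A(1+t)+2\pi\Xi(s-t),
$$
with $A$ large. By the left-hand side of (14), the interval contributes at least
$$
\frac{\Omega^2}{6\Xi}\log\frac{1+t'}{1+t}-C .
$$

Since $\Xi\le(d-1)\Omega$ and $\Omega\ge2$, the coefficient is at least $1/(3(d-1))$. Equality holds exactly when there are $2d$ components of charge $1/d$ and all the others have charge $0$. Call such an interval *perfect*.

The coefficient takes finitely many values, and $\log\tau(\mathfrak m)\ge z_dn-\alpha_d\log n-C$. Hence every interval that is not perfect satisfies $1+t'\le C(1+t)$. There are at most $D$ intervals. So there are perfect times $s_1\le C$ and $s_2\ge c\sqrt n$.

Define the clusters by the components of $U(s_1)$. They have bounded diameter and the required curvatures. No charge is negative after time $s_1$, so the $2d$ positive components keep expanding. They are still distinct at time $s_2$. Their mutual distances at time $s_1$ are therefore at least $s_2-s_1$. ∎

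## 5. Probabilistic study: the freezing transition

Let $b(\mathfrak m)$ be the number of $2$-connected blocks of $\mathfrak m$. For $u>0$, let $\mathrm M_n^{(\beta,u)}$ be a rooted map with $n$ edges, sampled with probability proportional to $u^{b(\mathfrak m)}\tau(\mathfrak m)^\beta$. Let $Z_n(\beta,u)$ be the normalizing constant. For $\beta=1$, this is the underlying map in the model of [1]. Throughout this section, $d=4$.

**Theorem 10.** *Fix $u>0$. There is $C=C(u)$ such that the following holds for every sequence $\beta=\beta_n\ge1$, with probability tending to $1$.*

**Defect phase.** *If $\beta\le\frac14\log n$, then $\sqrt n\le\operatorname{def}(\mathrm M_n^{(\beta,u)})\le Cn/\beta$.*

**Crystalline phase.** *If $\beta\ge C\log n$, then $\mathrm M_n^{(\beta,u)}$ satisfies the conclusions of Theorem 8 with $\varepsilon=1/e$. In this phase,*
$$
\frac1\beta\log Z_n(\beta,u)=\frac{2\mathrm G}\pi\,n-\frac7{18}\log n+O(1).
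$$

*Proof.* Let $X(\mathfrak m)=\log(\max_{\mathcal M_n^4}\tau/\tau(\mathfrak m))$. By Theorem 7, $\operatorname{def}\le C(1+X)$. There are at most $12^n$ rooted maps, and $b\le n$. So $X\le Cn/\beta$ with high probability, which gives the upper bound in the defect phase.

For the lower bound, consider the maps of defect at most $\sqrt n$. All but $O(\sqrt n)$ of their edges are incident only to vertices and faces of degree $4$. The weight does not depend on the root, so up to a factor $1+o(1)$ we may assume that the root edge is of this kind.

Delete the root edge if it is a loop, and contract it if it is a bridge. Otherwise, one of these two operations keeps its block $2$-connected [29], and we perform that one. The effective resistances of the edge and of its dual are then at least $1/4$. So in all cases $\tau$ is divided by at most $4$, and $b$ changes by at most $1$. Re-root at the place of the operation, which can then be reversed in $O(1)$ ways.

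Now add a pendant edge in any of the $2n-2$ corners. Each resulting map has $O(\sqrt n)$ leaves, so it is obtained $O(\sqrt n)$ times. Hence
$$
\mathbb P\big(\operatorname{def}\le\sqrt n\big)\le C\,4^\beta/\sqrt n,
$$
which tends to $0$ when $\beta\le\frac14\log n$.

For the crystalline phase, we first note that at most $n^{CD}$ rooted maps have defect at most $D$. Indeed, $S$ has a Delaunay triangulation with vertices at the cone points [19]. It has at most $3D$ edges, whose squared lengths are integers of size $O(n^2)$, since $S$ is tiled by unit squares. These data determine $S$. There remain polynomially many choices for the tiling and the root.

Next, apply Theorem 1 and (13) to each block. Since $\tau$ is multiplicative over blocks, this gives $\log\tau(\mathfrak m)\le z_4n-8c_0b(\mathfrak m)$. Thus $b\le C(\log n+X)$.

It follows that the sum of $u^b$ over the maps with $X\le x$ is at most $n^{C(1+x)}$, while a maximizer has $u^b\ge n^{-C}$. Therefore
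$$
\mathbb P(X>1)\le\sum_{j\ge1}n^{C(j+3)}e^{-\beta j}.
$$
This tends to $0$ when $\beta$ is at least a large multiple of $\log n$. The same estimates give $\log Z_n=\beta\log\max\tau+O(\log n)$. Theorems 7 and 8 conclude the proof. ∎

## 6. Perspectives

Theorem 8 does not identify the shape of the extremal maps. One expects a flat sphere with $2d$ equal cone angles that maximizes the determinant of the Laplacian at fixed area. For triangulations, the natural candidate is the regular icosahedron.

The exponent $\alpha_d$ has two parts. The term $1/3$ comes from the topology of the sphere. It agrees with the prediction of Liouville theory for fixed large $\beta$, namely a polynomial correction $n^{-\beta/3+O(1)}$ in $Z_n$. The term $1/(6(d-1))$ comes from the quantization of curvature. It should disappear once there are enough defects to spread the curvature, so we expect a round sphere when $1\ll\beta\ll\log n$. Proving this would require control of the entropy of the defects, which Theorem 1 does not provide.

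Finally, spanning trees are the limit $q\to0$ of the self-dual Potts model. It would be interesting to know whether an analogue of Theorem 1 holds for other values of $q$, with Baxter's free energy in place of $\mathsf f$ and the inequality reversed when the central charge is positive.

## References

1. M. Albenque, É. Fusy, Z. Salvy. Phase transition for tree-rooted maps. *AofA 2024*, LIPIcs 302.
2. D. Boulatov, V. Kazakov, I. Kostov, A. Migdal. Analytical and numerical study of a model of dynamically triangulated random surfaces. *Nuclear Phys. B* 275, 1986.
3. K. Buchin, A. Schulz. On the number of spanning trees a planar graph can have. *ESA 2010*; arXiv:0912.0712.
4. A. Champanerkar, I. Kofman, J. Purcell. Geometrically and diagrammatically maximal knots. *J. London Math. Soc.* 94, 2016.
5. T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. *Rev. Mat. Iberoam.* 15, 1999.
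6. D. Douglas, R. Kenyon, N. Ovenhouse, S. Panitch, S. Tata. A quantum N-dimer model. arXiv:2510.07543.
7. F. Fiala. Le problème des isopérimètres sur les surfaces ouvertes à courbure positive. *Comment. Math. Helv.* 13, 1941.
8. W. Fleurat, Z. Salvy. A phase transition in block-weighted random maps. *Electron. J. Probab.* 29, 2024.
9. A. Goncharov, R. Kenyon. Dimers and cluster integrable systems. *Ann. Sci. Éc. Norm. Supér.* 46, 2013.
10. E. Gwynne, N. Holden, J. Pfeffer, G. Remy. Liouville quantum gravity with matter central charge in (1,25): a probabilistic approach. *Comm. Math. Phys.* 376, 2020.
11. N. Holden, P. Yu. The circle packing and Riemann uniformization embedding of tree-weighted planar maps converge to Liouville quantum gravity. arXiv:2610.10505.
12. K. Izyurov, M. Khristoforov. Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces. *Comm. Math. Phys.* 394, 2022.
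13. R. Jerrard. Lower bounds for generalized Ginzburg–Landau functionals. *SIAM J. Math. Anal.* 30, 1999.
14. M. Jimbo, T. Miwa, M. Okado. Solvable lattice models whose states are dominant integral weights of $A^{(1)}_{n-1}$. *Lett. Math. Phys.* 14, 1987.
15. R. Kenyon. Tiling a rectangle with the fewest squares. *J. Combin. Theory Ser. A* 76, 1996.
16. R. Kenyon. The asymptotic determinant of the discrete Laplacian. *Acta Math.* 185, 2000.
17. R. Kenyon. The Laplacian and Dirac operators on critical planar graphs. *Invent. Math.* 150, 2002.
18. I. G. Macdonald. *Symmetric Functions and Hall Polynomials*, 2nd ed. Oxford, 1995.
19. H. Masur, J. Smillie. Hausdorff dimension of sets of nonergodic measured foliations. *Ann. of Math.* 134, 1991.
20. H. Murakami, T. Ohtsuki, S. Yamada. Homfly polynomial via an invariant of colored plane graphs. *Enseign. Math.* 44, 1998.
21. OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprint, github.com/openai/math, 2026.
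22. B. Osgood, R. Phillips, P. Sarnak. Extremals of determinants of Laplacians. *J. Funct. Anal.* 80, 1988.
23. A. Polyakov. Quantum geometry of bosonic strings. *Phys. Lett. B* 103, 1981.
24. A. Ribó Mor. *Realization and Counting Problems for Planar Structures*. PhD thesis, FU Berlin, 2006.
25. L.-H. Robert. A new way to evaluate MOY graphs. arXiv:1512.02370.
26. L.-H. Robert, E. Wagner. A closed formula for the evaluation of $\mathfrak{sl}_N$-foams. arXiv:1702.04140.
27. É. Sandier. Lower bounds for the energy of unit vector fields and applications. *J. Funct. Anal.* 152, 1998.
28. A. Stoimenow. Maximal determinant knots. *Tokyo J. Math.* 30, 2007.
29. W. T. Tutte. Connectivity in matroids. *Canad. J. Math.* 18, 1966.
30. H. Wenzl. Hecke algebras of type $A_n$ and subfactors. *Invent. Math.* 92, 1988.
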